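\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\ol}{\overline}
\newcommand{\KL}{\mathrm{KL}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Critical percolation with columnar disorder:\\ the sharp condition on slabs, and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Bernoulli percolation in which the edges of a family of parallel columns are open with probability $q\in(p_c,1)$ and all other edges with probability $p$. On the slab $\Z_+^2\times\{0,\dots,k\}$, with columns indexed by an arbitrary set $\Lambda\subset\Z_+$, we prove that percolation occurs for some $p<p_c$ if and only if $\Lambda$ has positive lower density. For a renewal process, this says that the gaps have finite mean. It removes the high moment assumption from a theorem of Castro, Sanchis and Silva, and shows that the threshold on the tail exponent which they anticipated does not exist. We also prove that on $\Z^d$, for every $d\geq3$, independently selected lines of any positive density lower the critical point. As a by-product, the randomly stretched square lattice has a non-trivial phase transition exactly when its spacings have finite mean.
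\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

Aizenman and Grimmett \cite{AG} proved that reinforcing a periodic set of edges strictly lowers the critical point of Bernoulli percolation. Their argument needs every edge to lie within bounded distance of the reinforced set. This fails for columnar disorder, which goes back to the work of McCoy and Wu \cite{MW} on the Ising model: entire lines are modified, and the gaps between them are unbounded.

The basic example is the Brochette model of Duminil-Copin, Hil\'ario, Kozma and Sidoravicius \cite{DHKS}. They select the columns of $\Z^2$ independently with any positive density, make them supercritical, and show that the system percolates even when the other edges are slightly subcritical. Castro, Sanchis and Silva \cite{CSS} extended this to slabs, with columns at the arrivals of a renewal process whose gaps satisfy $\P(\xi>t)\le ct^{-\phi}$. Their theorem requires $\phi$ to exceed a constant $\phi_0(k)$ depending on the thickness $k$. They expected the conclusion to fail for $\phi$ below some threshold greater than one, and they raised the problem of treating $\Z^3$.

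Both papers compare the model with homogeneous percolation in a box without large gaps, and then use a polynomial bound on the correlation length. This is the origin of the restriction on $\phi$. It is also the obstacle on $\Z^3$, where the bound of \cite{DKT} is only exponential. Two recent variants are planar: Borel, S\'a, Sanchis and Silva \cite{BSSS} reinforce the intersections of random rows and columns, and Leproult and Vares \cite{LV} treat oriented percolation with independently selected lines.

A second obstacle is the multiscale analysis that deals with the large gaps. In \cite{CSS} it is adapted from the work of Hil\'ario, S\'a, Sanchis and Teixeira \cite{HSST} on the randomly stretched square lattice. That paper proves a phase transition when the spacings have a moment of order greater than one, excludes it when a moment of order less than one is infinite, and asks whether the first moment decides. The sufficient condition was weakened in \cite{GLSS}, but not to the first moment.

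In this work we determine exactly which sets of columns lower the critical point of a slab, and we treat the Brochette model on $\Z^d$ for all $d\ge3$. No bound on the correlation length is used, and an exact inequality replaces the multiscale analysis of the environment.

\subsection{Model and main results}

For $k\ge0$, let $\S_k=\Z^2\times\{0,\dots,k\}$ and $\S_k^+=\Z_+^2\times\{0,\dots,k\}$, with nearest-neighbour edges, and let $p_c=p_c(\S_k)$. Given $\Lambda\subset\Z_+$, let $\P^\Lambda_{p,q}$ be the product measure on $\S_k^+$ under which edges with both endpoints in $\Lambda\times\Z_+\times\{0\}$ are open with probability $q$, and the others with probability $p$. This is the model of \cite{CSS}. Write
\[
\underline d(\Lambda)=\liminf_{x\to\infty}|\Lambda\cap[0,x]|/x .
\]

\begin{theorem}\label{thm:slab}
Let $k\ge0$, $q\in(p_c,1)$ and $\Lambda\subset\Z_+$.
\begin{enumerate}
\item[(i)] If $\underline d(\Lambda)>0$, there is $\delta>0$, depending only on $k$, $q$ and $\underline d(\Lambda)$, such that $\P^\Lambda_{p_c-\delta,q}(o\lr\infty)>0$.
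\item[(ii)] If $\underline d(\Lambda)=0$, then $\P^\Lambda_{p,q}(o\lr\infty)=0$ for every $p<p_c$.
\end{enumerate}
\end{theorem}

Taking $\Lambda=\Z_+$ in (i) shows that $p_c(\S_k^+)=p_c$, so our $p_c$ agrees with that of \cite{CSS}. Part (i) applies almost surely to every non-empty stationary ergodic environment. For renewal processes, the strong law of large numbers gives the following.

\begin{corollary}
Let $\Lambda$ be a renewal process with gaps distributed as $\xi$ and any finite delay, and let $q\in(p_c,1)$. If $\E\xi<\infty$, there is $\delta=\delta(k,q,\E\xi)>0$ such that $\P^\Lambda_{p_c-\delta,q}(o\lr\infty)>0$ almost surely. If $\E\xi=\infty$, then almost surely there is no percolation for any $p<p_c$.
\end{corollary}

In particular, Theorem 1 of \cite{CSS} holds for every $\phi>1$ and every $k$.

We turn to $\Z^d$. For $\Lambda\subset\Z^{d-1}$, let $\P^\Lambda_{p,q}$ give parameter $q$ to the edges of the lines $\{x\}\times\Z$, $x\in\Lambda$, and parameter $p$ to the others. In this setting $p_c$ means $p_c(\Z^d)$.

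\begin{theorem}\label{thm:Zd}
Let $d\ge3$, $q\in(p_c,1)$ and $\rho\in(0,1]$. Let $\Lambda$ contain each point of $\Z^{d-1}$ independently with probability $\rho$. There is $\delta=\delta(d,q,\rho)>0$ such that $\P^\Lambda_{p_c-\delta,q}(o\lr\infty)>0$ for almost every $\Lambda$.
\end{theorem}

The last result answers the question of \cite{HSST}. Given positive numbers $\xi_1,\xi_2,\dots$, open the vertical edges of $\Z_+^2$ with probability $p$, and the edges between columns $j-1$ and $j$ with probability $p^{\xi_j}$, all independently.

\begin{theorem}\label{thm:stretched}
This model percolates for some $p<1$ if and only if $\limsup_{W}\frac1W\sum_{j\le W}\xi_j<\infty$. For i.i.d.\ spacings, this holds almost surely if $\E\xi_1<\infty$ and fails almost surely otherwise.
\end{theorem}

We do not characterize the admissible sets $\Lambda$ on $\Z^d$ for $d\ge3$, and we do not study sets of zero lower density at $p=p_c$.

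\subsection{Notation}

A configuration is identified with its set of open edges, and $\P_p$ is homogeneous percolation. For parameters $\mathbf p=(p_e)$, we write $\theta(\mathbf p)$ for the probability that the origin $o$ lies in an infinite cluster. An edge \emph{touches} a set of vertices if it has an endpoint in that set. Distances are in the $\ell^\infty$ norm, and $B_r(z)$ is the ball of radius $r$ about $z$, with $B_r=B_r(0)$. The constants $c,C>0$ may change from line to line.

On the slab, $\pi$ is the projection onto $\Z^2$, and $\ol S=\pi^{-1}(S)$ for $S\subset\Z^2$. A \emph{fibre} is the preimage of a point. If $S$ is a rectangle, a horizontal or vertical \emph{crossing} of $\ol S$ is an open path in $\ol S$ joining the corresponding opposite sides.

The \emph{position} $x(e)$ of an edge is the first coordinate (on the slab), or the first $d-1$ coordinates (on $\Z^d$), of its lexicographically smaller endpoint. We write $\ell(e)$ for the distance from $x(e)$ to $\Lambda$.

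\section{Proof overview and tools}

Both main proofs begin by spreading the reinforcement over all edges. This is a weighted form of the method of \cite{AG}.

\begin{proposition}\label{prop:spread}
On $\S_k^+$ or $\Z^d$, let $q\in(p_c,1)$. There is $\beta\in(0,1-p_c)$ such that, for all $p\in[p_c/2,p_c]$ and all $\Lambda\ne\emptyset$,
\[
\P^\Lambda_{p,q}(o\lr\infty)\ge\theta\big((p+\beta^{1+\ell(e)})_e\big).
\]
\end{proposition}

\begin{proof}
Consider parameters in $[p_c/2,q]$. The function $\theta$ is affine in each $p_e$, and its slope $I_e$ is the probability that $e$ is pivotal. We claim that $I_e\le C_0I_f$ whenever $e$ and $f$ share a vertex $v$.

Let $D$ be the set of vertices within distance $1$ of $v$. It induces a $2$-connected graph. Suppose that $e$ is pivotal, and take an infinite self-avoiding path from $o$ that is open when $e$ is. Let $a\neq b$ be its first and last vertices in $D$. By Menger's theorem, $D$ contains a self-avoiding path $\gamma$ from $a$ to $b$ through $f$. Among the edges touching $D$, open those of $\gamma$ and those by which the infinite path first enters and last leaves $D$, and close the rest. Now $f$ is pivotal. Indeed, with $f$ closed, the new configuration is a subgraph of the old one with $e$ closed, together with two pendant paths at $a$ and $b$. Only edges touching $D$ were changed, so the claim follows.

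Let $f(e)$ be a reinforced edge nearest to $e$ in the line graph, at distance $r(e)$. Then $I_e\le C_0^{r(e)}I_{f(e)}$. Start from the parameters $p+\beta_0^{1+r(e)}$. For each non-reinforced edge $e$ in turn, lower $p_e$ to $p$ while raising $p_{f(e)}$ at $C_0^{r(e)}$ times the speed. This never decreases $\theta$. If $\Delta$ bounds the degrees of the line graph, a reinforced edge ends with parameter at most $p+\sum_{r\ge0}(\Delta C_0)^r\beta_0^{1+r}$, which is at most $q$ for small $\beta_0$. We may pass to the limit because $\theta$, a decreasing limit of polynomials, is upper semicontinuous under pointwise convergence. Since $r(e)\le C(1+\ell(e))$, we can take $\beta=\beta_0^{C+1}$.
\end{proof}

On the slab, we coarse-grain the model to a planar one whose parameters depend only on the column. The next inequality handles such models. Each column contributes one factor, regardless of how the weak columns are arranged.

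\begin{proposition}\label{prop:layered}
Consider independent bond percolation on $\{1,\dots,W\}\times\{0,\dots,H\}$. Suppose that the vertical edges of column $j$ are closed with probability $b_j$, and that the edges between columns $j$ and $j+1$ are open with probability $r_j>0$. Then
\begin{equation}\label{eq:layered}
\P(\text{no vertical crossing})\le(H+1)\prod_{j=1}^Wb_j\prod_{j=1}^{W-1}\frac2{r_j}.
\end{equation}
\end{proposition}

To produce strong columns, let
\[
Q=[-n,n]\times[0,2Ln],\qquad Q^+=[-n,n]\times[-n,(2L+1)n].
\]
A pair $(\omega,F)$ of edge sets is \emph{good} if both of the following hold:
\begin{enumerate}
\item[(a)] the lower and upper halves of $\ol Q$ each have a horizontal crossing in $\omega$;
\item[(b)] any two horizontal crossings of $\ol Q$ in $\omega$ are joined inside $\ol{Q^+}$ by edges of $\omega\cup F$.
\end{enumerate}

\begin{proposition}\label{prop:block}
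For every $\eta>0$ there are integers $L\ge4$ and $K$ with the following property. Let $h\in(0,1)$ and $n\ge n_0(\eta,h)$, and let $\omega\sim\P_{p_c}$ and $\xi\sim\P_h$ be independent configurations on $\S_k$. With probability at least $1-\eta$, there is $F\subset\xi$ with $|F|\le K$ such that $(\omega,F)$ is good.
\end{proposition}

The point is that $K$ does not depend on $h$. After a suitable choice of scale, the few edges of $F$ lie close to $\Lambda$ for most positions of the block along $\Lambda$.

We use three facts about slabs from Newman, Tassion and Wu \cite{NTW}. They are Theorem 3.1, Corollary 3.2, and Theorem 3.7 with the third remark after it (combined with Harris' inequality), in the numbering of the arXiv version. For $k=0$ they are classical \cite{G}.
\begin{enumerate}
\item[(T1)] At $p_c$, crossing probabilities of large rectangles of bounded aspect ratio are bounded away from $0$ and $1$.
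\item[(T2)] At $p_c$, for every $n\geq1$, the annulus $\ol{B_{2n}\setminus B_n}$ contains an open circuit surrounding $\ol{B_n}$ with probability at least $c$. An open path joins $\ol{B_n}$ to the boundary of $\ol{B_{2n}}$ with probability at most $1-c$.
\item[(T3)] Let $p\in[p_c/2,p_c]$ and let $S$ be a rectangle with sides at least $5$. Let $A_1,\dots,A_4$ be arcs of its boundary, in cyclic order and at mutual distance at least $5$. Then, for connections inside $\ol S$,
\[
\P_p(\ol{A_1}\lr\ol{A_2})\ge c\,\P_p(\ol{A_1}\lr\ol{A_3})\,\P_p(\ol{A_2}\lr\ol{A_4}).
\]
\end{enumerate}
We also use the theorem of Liggett, Schonmann and Stacey \cite{LSS}. For every $b>0$ and every range of dependence, a finitely dependent family of events indexed by edges of $\Z^2$ dominates an independent family of density $1-b$, provided each event has probability close enough to $1$.

On $\Z^d$ we have no analogue of (T1), and an entropy inequality replaces Proposition \ref{prop:block}. Let $E$ be a finite set, $p,h\in(0,1)$ and $p'=p+h(1-p)$. For a law $\nu$ on $\{0,1\}^E$, let $\nu'$ be the law of $\omega\cup\xi$, where $\omega\sim\nu$ and $\xi\sim\P_h$ are independent. For $U\subset E$, let $\mu^U$ be the product measure with density $p$ on $U$ and $p'$ off $U$. We write $\KL$ for relative entropy.

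\begin{proposition}\label{prop:entropy}
Let $\nu$ be supported on an increasing event $\mathcal A$, and let $U$ be a random subset of $E$ with $\P(e\in U)\le\alpha$ for every $e$. Then
\[
\E\big[1-\mu^U(\mathcal A)\big]\le\KL(\nu'\,\|\,\P_{p'})+\alpha\,\KL(\nu\,\|\,\P_p).
\]
\end{proposition}

The set $U$ will consist of the edges far from the selected lines. No independence is required of it, and the right-hand side involves only homogeneous percolation.

Section \ref{sec:layered} proves Proposition \ref{prop:layered} and Theorem \ref{thm:stretched}. Section \ref{sec:block} proves Proposition \ref{prop:block}, and Section \ref{sec:slab} deduces Theorem \ref{thm:slab}. Section \ref{sec:Zd}, which is independent of these three sections, proves Proposition \ref{prop:entropy} and Theorem \ref{thm:Zd}.

\section{Crossing probabilities in layered percolation}\label{sec:layered}

\subsection{Proof of Proposition \ref{prop:layered}}

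We compare percolation with a layered Ising model. The operators below are the fermions of Schultz, Mattis and Lieb \cite{SML}. The combination $\Psi^\pm$ is a version of the boundary zero mode behind Peschel's formula for the surface magnetization \cite{P}; see also \cite{F}. We give the whole computation.

Put $a_j=r_j/(2-r_j)\in[r_j/2,1]$. Given spins $\pm1$ on the vertices, assign to a horizontal edge with spins $\sigma,\sigma'$ the weight $1+a_j\sigma\sigma'$, which is proportional to $1-r_j+r_j\mathbf 1_{\sigma=\sigma'}$. Assign to a vertical edge the weight $b_j+(1-b_j)\mathbf 1_{\sigma=\sigma'}$. Let $\mathcal Z^\pm$ be the partition function with spins $+$ on the bottom row and $\pm$ on the top row. Let $\kappa$ be the number of percolation clusters meeting neither of these rows. Expanding the weights gives
\begin{equation}\label{eq:FK}
\frac{\mathcal Z^-}{\mathcal Z^+}=\frac{\E[2^\kappa;\ \text{no vertical crossing}]}{\E[2^\kappa]}\ge\P(\text{no vertical crossing}),
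\end{equation}
by Harris' inequality, since $\kappa$ is decreasing.

Consider the vector space with orthonormal basis $\{|\sigma\rangle:\sigma\in\{\pm1\}^W\}$. Let $X_j$ flip the $j$th spin, and let $Z_j$ multiply $|\sigma\rangle$ by $\sigma_j$. The matrices
\[
U=\prod_{j<W}(1+a_jZ_jZ_{j+1}),\qquad V=\prod_{j\le W}(1+b_jX_j),\qquad M=U(VU)^H
\]
have non-negative entries, and $\mathcal Z^\pm=\langle\pm|M|+\rangle$, where $|\pm\rangle$ are the constant configurations.

Set $A_j=X_1\cdots X_{j-1}Z_j$ and $B_j=A_jX_j$. The matrix $X_j$ anticommutes with $A_j$ and $B_j$. The matrix $Y_j=Z_jZ_{j+1}$ anticommutes with $B_j$ and $A_{j+1}$, and $A_{j+1}Y_j=-B_j$. Each of $X_j,Y_j$ commutes with all the other $A_i$ and $B_i$. Multiplying out, we find
\begin{align*}
(A_j-b_jB_j)(1+b_jX_j)&=(1-b_j^2)A_j=(1+b_jX_j)(A_j+b_jB_j),\\
(A_{j+1}+a_jB_j)(1+a_jY_j)&=(1-a_j^2)A_{j+1}=(1+a_jY_j)(A_{j+1}-a_jB_j).
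\end{align*}
Let $w_1=1$, $w_{j+1}=w_jb_j/a_j$ and $\epsilon=w_Wb_W$, and define
\[
\Psi^\pm=\sum_{j\le W}w_j(A_j\pm b_jB_j)=A_1+\sum_{j<W}w_{j+1}(A_{j+1}\pm a_jB_j)\pm\epsilon B_W .
\]
The first expression gives $\Psi^-V=V\Psi^+$, and the second gives $\Psi^+U=U(\Psi^-+2\epsilon B_W)$. Therefore
\begin{equation}\label{eq:comm}
M\Psi^--\Psi^+M=-2\epsilon\sum_{t=0}^H(UV)^tU\,B_W\,(VU)^{H-t}.
\end{equation}

Evaluate \eqref{eq:comm} between $\langle-|$ and $|+\rangle$. The vectors $A_j|+\rangle$, $-B_j|+\rangle$, $-\langle-|A_j$ and $-\langle-|B_j$ are basis vectors. Hence $\Psi^-|+\rangle\ge|+\rangle$ and $-\langle-|\Psi^+\ge\langle-|$ entrywise, and the left-hand side is at least $2\mathcal Z^-$.

On the right, $-B_W=X_1\cdots X_WZ_W$. The global flip $X_1\cdots X_W$ commutes with $U$ and $V$ and turns $\langle-|$ into $\langle+|$. So each term of the sum has absolute value at most $\mathcal Z^+$. Thus $\mathcal Z^-\le(H+1)\epsilon\mathcal Z^+$, and \eqref{eq:layered} follows from \eqref{eq:FK}. \qed

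\medskip
Planar duality gives a second form. On $\{0,\dots,W\}\times\{0,\dots,H\}$, let the edges between columns $j-1$ and $j$ be open with probability $u_j$, and let the vertical edges of column $j$ be closed with probability $v_j>0$. Then
\begin{equation}\label{eq:dual}
\P(\text{horizontal crossing})\le(H+2)\prod_{j=1}^Wu_j\prod_{j=1}^{W-1}\frac2{v_j}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:stretched}}

Suppose that $\sum_{j\le W}\xi_j\le mW$ for all large $W$. Take $p$ so close to $1$ that $2(1-p)p^{-m}\le e^{-4}$ and $p^{2m}\ge e^{-1/2}$. Let $W_i=2^i$ and $H_i=\lceil e^{W_i}\rceil$. By \eqref{eq:layered}, the rectangle $[0,W_i]\times[0,H_{i+1}]$ has no vertical crossing with probability at most $(H_{i+1}+1)e^{-4W_i}$. Each row of $[0,W_{i+1}]\times[0,H_i]$ is open with probability at least $e^{-W_i/2}$. By Borel--Cantelli, the vertical crossing and an open row both exist for all large $i$. Together they form an infinite cluster.

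Conversely, fix $p<1$ and let $W\to\infty$ along a sequence on which $\frac1W\sum_{j\le W}\xi_j\to\infty$. Let $H=\lceil W(1-p)^{-W-1}\rceil$. With probability tending to $1$, some row of vertical edges of $[0,W]\times[0,H]$ is entirely closed. By \eqref{eq:dual}, the probability of a horizontal crossing is at most $e^{CW}p^{\xi_1+\dots+\xi_W}$, which tends to $0$. So the cluster of the origin is almost surely finite. \qed

\section{Proof of Proposition \ref{prop:block}}\label{sec:block}

In this section $\omega\sim\P_{p_c}$ and $\xi\sim\P_h$ are independent. For sets of vertices $X,Y$, an \emph{$m$-link} from $X$ to $Y$ is a path from $X$ to $Y$ in which at most $m$ edges are taken from $\xi$, while the others belong to $\omega$ and touch neither $X$ nor $Y$. The existence of a link does not depend on the states in $\omega$ of the edges touching $X\cup Y$.

\begin{lemma}\label{lem:close}
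Let $1\le r\le R$. Let $X,Y$ be connected sets whose projections each meet both $B_r(z)$ and the complement of $B_R(z)$. The probability that $\ol{B_R(z)}$ contains no $(2k+2)$-link from $X$ to $Y$ is at most $(1-ch^{2k+2})^{\lfloor\log_2(R/r)\rfloor}$.
\end{lemma}

\begin{proof}
Consider one of the dyadic annuli about $z$ between the radii $r$ and $R$. By (T2), it contains a surrounding circuit of $\omega$ with probability at least $c$. The projection of this circuit meets $\pi(X)$ and $\pi(Y)$. So the circuit contains a path, possibly a single vertex, from $\ol{\pi(X)}$ to $\ol{\pi(Y)}$ with no interior vertex in either set. We get a link if $\xi$ contains the first and last edges of this path and the edges of the two fibres at its ends. This has conditional probability at least $h^{2k+2}$. Different annuli are independent.
\end{proof}

\begin{lemma}\label{lem:step}
For every $L$ there is $c_L>0$ such that the following holds for every $h$ and all $n$ large enough in terms of $L$ and $h$. Let $X,Y\subset\ol{Q^+}$ be connected sets, each containing a path in $\ol Q$ from its left side to its right side. With probability at least $c_L$, there is a $(4k+4)$-link from $X$ to $Y$ in $\ol{Q^+}$.
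\end{lemma}

\begin{proof}
Let $D=[-n/2,n/2]\times[0,2Ln]$ and $r=\lfloor\epsilon n\rfloor$, where $\epsilon=\epsilon(h)>0$ is small. Suppose first that some $B_r(z)$ with $z\in D$ meets both $\pi(X)$ and $\pi(Y)$. Then Lemma \ref{lem:close} with $R=n/4$ gives a link with probability at least $1/2$, by the choice of $\epsilon$. Assume from now on that there is no such $z$.

Let $\omega'$ be the restriction of $\omega$ to $\ol{Q^+}\setminus(X\cup Y)$. Call a set $Z$ \emph{useful} if there are $z\in D\cap\pi(X)$ and $z'\in D\cap\pi(Y)$, both within distance $1$ of $\pi(Z)$. By (T1), $\ol D$ has a vertical crossing with probability at least $c(L)>0$. Such a crossing contains a path from $\ol{\pi(X)}$ to $\ol{\pi(Y)}$ with no interior vertex in either set. Its interior lies in a useful cluster of $\omega'$.

For a useful set, $z$ and $z'$ are more than $r$ apart, so its projection has diameter at least $r-2$. Cover $Q^+$ by $C(\epsilon,L)$ balls of radius $r/10$. Every useful cluster joins one of these balls to the boundary of the concentric ball of twice the radius. By (T2) and the BK inequality, the expected number of useful clusters is at most $C'(\epsilon,L)$, uniformly in $n$.

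Fix a connected useful set $Z$ with its points $z,z'$. The event that $Z$ is a cluster of $\omega'$ depends only on edges touching $Z$. Given this event, Lemma \ref{lem:close} provides $(2k+2)$-links from $X$ to $Z$ in $\ol{B_{r/2}(z)}$ and from $Z$ to $Y$ in $\ol{B_{r/2}(z')}$, except with a probability that tends to $0$ as $n\to\infty$, uniformly in $X,Y,Z$. The first ball avoids $Y$ and the second avoids $X$. So the two links combine, through $Z$, into a $(4k+4)$-link from $X$ to $Y$.

Summing over $Z$, the probability that some useful cluster lacks one of its two links is $o(1)$. The lemma follows with $c_L=c(L)/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
By (T1) and independence, we can choose $L\ge 4$ so that (a) fails with probability at most $\eta/3$. Call a cluster of the restriction of $\omega$ to $\ol Q$ \emph{spanning} if it contains a horizontal crossing. Let $M$ be the number of spanning clusters. By (T1) and the BK inequality, $M$ has a geometric tail, uniformly in large $n$. Choose $M_0$ and $J$, independent of $h$ and $n$, such that
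\[
\P(M>M_0)\le\eta/3,\qquad \E[M^2]\,(1-c_L)^J\le\eta/3 .
\]
We may assume that $\xi$ contains independent configurations $\xi_1,\dots,\xi_J$ of law $\P_{h/J}$.

Condition on the event that two given sets $X$ and $Y$ are distinct spanning clusters. This event depends only on edges touching $X\cup Y$. Put $X_0=X$. Let $X_i$ be the set of vertices reached from $X_{i-1}$ by a path in $\ol{Q^+}$ with at most $4k+4$ edges taken from $\xi_i$, the others belonging to $\omega$ and touching neither $X_{i-1}$ nor $Y$. The set $X_i$ is connected and contains $X_{i-1}$. To determine it, we need to inspect $\omega$ only on edges touching $X_i$.

Hence Lemma \ref{lem:step}, with $h/J$ in place of $h$, applies at every stage. Given the past, $X_{i+1}$ meets $Y$ with probability at least $c_L$. So, except with probability $(1-c_L)^J$, the clusters $X$ and $Y$ are joined by $\omega$ and at most $J(4k+4)$ edges of $\xi$. Summing over $X$ and $Y$, the probability that some pair of spanning clusters is not joined in this way is at most $\eta/3$. The proposition follows with $K=M_0^2J(4k+4)$.
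\end{proof}

\section{Proof of Theorem \ref{thm:slab}}\label{sec:slab}

\subsection{Long horizontal crossings}

Let $a_p(m,n)$ be the probability under $\P_p$ that $\ol{[0,m]\times[0,n]}$ has a horizontal crossing.

\begin{lemma}\label{lem:long}
There is $c_1=c_1(k)\in(0,1)$ with the following property. For every $n\ge20$, all $p\le p_c$ close enough to $p_c$ in terms of $n$, and all $m\ge2n$,
\[
a_p(m+n,n)\ge c_1a_p(m,n)\qquad\text{and}\qquad c_1^{m/n}\le a_p(m,n)\le1-c_1 .
\]
\end{lemma}

\begin{proof}
By (T1) and continuity in $p$, rectangles with sides in $[n/2,3n]$ have crossing probabilities in $[c,1-c]$. It therefore suffices to prove the first inequality. Let $I=[m-n+5,m-5]$ and $I'=[m-2n+5,m-n]$.

Apply (T3) in $[0,m]\times[0,n]$, to a horizontal crossing and a vertical crossing above $I$. It shows that the left side is joined to $\ol{I\times\{n\}}$ with probability at least $c\,a_p(m,n)$. In the same way, in $[m-2n,m+n]\times[0,n]$, the right side is joined to $\ol{I'\times\{n\}}$ with probability at least $c$. On the boundary of $[0,m+n]\times[0,n]$, the right side, the left side, $I'\times\{n\}$ and $I\times\{n\}$ are in cyclic order. A third application of (T3) concludes.
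\end{proof}

\subsection{The block construction}

Assume that $\underline d(\Lambda)>0$ and put $\rho=\underline d(\Lambda)/2$. Take $\beta$ from Proposition \ref{prop:spread}. Let $\omega\sim\P_p$, and let $\zeta$ contain each edge independently with probability $\beta^{1+\ell(e)}$, independently of $\omega$.

\begin{lemma}\label{lem:vertical}
There are $\gamma>0$, $T_0$ and $p_0<p_c$, depending only on $k,q,\rho$, such that for all $p\in[p_0,p_c]$, all large $x$ and all $H>T_0$,
\[
\P\big(\ol{[0,x]\times[T_0,H]}\text{ has no vertical crossing in }\omega\cup\zeta\big)\le(H+1)e^{-4\gamma x}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: constants.} Choose $b\in(0,1/4)$ with $(4b)^{\rho/20}\le c_1^2/e$. Let $\eta>0$ be small in terms of $b$ and $c_1$, as required in Step 3. Take $L$ and $K$ from Proposition \ref{prop:block}, and put $I=\lceil8K/(\rho\eta)\rceil$. Starting from $R_1=1$, define for $i\le I$
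\[
h_i=\beta^{1+R_i},\qquad n_i=\max\{20,n_0(\eta,h_i)\},\qquad R_{i+1}=\max\{R_i,n_i\}.
\]
Let $\Lambda_i$ be the set of integers within distance $R_i$ of $\Lambda$.

\textbf{Step 2: strong columns.} The sets $\Lambda_{i+1}\setminus\Lambda_i$ are disjoint. Given $x$, we can therefore choose $i\le I$ with
\[
|(\Lambda_{i+1}\setminus\Lambda_i)\cap[0,x]|\le(x+1)/I .
\]
Write $n=n_i$, $h=h_i$ and $T=Ln$. In Proposition \ref{prop:block}, select $F$ inside $\ol{Q^+}$ by a fixed rule, with $F=\emptyset$ when there is no such set. Let $w(u)$ be the expected number of edges of $F$ with position $u$. Then $w$ is supported on $[-n,n]$ and has total mass at most $K$. For $s\in\Lambda\cap[n,x-n]$, put
\[
m(s)=\sum_uw(u)\mathbf 1\{s+u\notin\Lambda_i\}.
\]
Every point $s+u$ with $|u|\le n$ lies in $\Lambda_{i+1}\cap[0,x]$. Hence $\sum_sm(s)\le K(x+1)/I\le\rho\eta x/4$. For large $x$, at least $\rho x/2$ values of $s$ thus satisfy $m(s)\le\eta$. Among them choose $s_1<\dots<s_W$ with
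\[
s_{j+1}-s_j\ge10n,\qquad W\ge\rho x/(20n).
\]

For $t\ge1$, let $G_{j,t}$ be the event that $(\omega,\zeta)$ is good in the translate of $Q$ by $(s_j,tT)$. We can couple $\zeta$ with $\xi\sim\P_h$ so that $\zeta$ contains every edge of $\xi$ whose position is in $\Lambda_i$. At $p=p_c$, this gives $\P(G_{j,t})\ge1-\eta-m(s_j)\ge1-2\eta$.

These events involve a bounded number of edges. We can therefore choose $p_0<p_c$, independent of $x$ and $\Lambda$, such that for $p\in[p_0,p_c]$ we have $\P(G_{j,t})\ge1-3\eta$ and Lemma \ref{lem:long} holds for $n_1,\dots,n_I$.

\textbf{Step 3: comparison with a layered model.} Let $y_j=0$ for even $j$ and $y_j=2n$ for odd $j$. The strips
\[
S_{j,t}=[s_j-n,s_{j+1}+n]\times[tT+y_j,\,tT+y_j+n]
\]
are pairwise disjoint. Let $E_{j,t}$ be the event that $\omega$ crosses $\ol{S_{j,t}}$ horizontally. On $\{1,\dots,W\}\times\{1,\dots,H+1\}$, declare
\begin{itemize}
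\item the edge from $(j,t)$ to $(j,t+1)$ open if $G_{j,t}$ occurs;
\item the edge from $(j,t)$ to $(j+1,t)$ open if $E_{j,t}\cap G_{j,t}\cap G_{j+1,t}$ occurs.
\end{itemize}

Associate with $(j,t)$ the cell $\ol{[s_j-n,s_j+n]\times[tT,(t+1)T]}$. If an edge is open, both of its cells have horizontal crossings in $\omega$, and all these crossings are connected in $\omega\cup\zeta$. So a vertical crossing of the coarse grid yields the crossing in the lemma, with $T_0=2L\max_in_i$.

Now condition on the indicators of all the events $E_{j,t}$. Distinct strips remain independent of each other, of the remaining edges and of $\zeta$. Call the \emph{middle} of $S_{j,t}$ the part with first coordinate strictly between $s_j+n$ and $s_{j+1}-n$, and call the other edges of the strip its \emph{ends}. Whatever the configuration on the ends, $E_{j,t}$ requires a crossing of the middle. The middle is shorter than the strip by at most $5n$. By Lemma \ref{lem:long},
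\[
\P(E_{j,t}\mid\text{ends})\le c_1^{-5}\,\P(E_{j,t}),\qquad \P(E_{j,t}^c)\ge c_1 .
\]
By Bayes' formula, the conditional law of the ends has density at most $c_1^{-5}$ with respect to their original law.

The event $G_{j,t}$ involves the ends of at most eight strips, and no middle. Its conditional probability is therefore at least $1-3c_1^{-40}\eta$. Moreover, these events remain finitely dependent, with an absolute range. Attach $G_{j,t}$ to the vertical edges and $G_{j,t}\cap G_{j+1,t}$ to the horizontal edges. For $\eta$ small, \cite{LSS} shows that these events conditionally dominate an independent family of density $1-b$.

Removing the conditioning, the coarse model dominates the layered model with $b_j=b$ and
\[
r_j=(1-b)\,a_p(s_{j+1}-s_j+2n,n)\ge\tfrac12c_1^{2(s_{j+1}-s_j)/n}.
\]

\textbf{Step 4: conclusion.} By Proposition \ref{prop:layered}, the coarse grid has no vertical crossing with probability at most
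\[
(H+1)(4b)^Wc_1^{-2x/n}\le(H+1)e^{-x/n}.
\]
The lemma follows with $4\gamma=1/\max_in_i$.
\end{proof}

\subsection{Positive lower density}

Choose $N\ge20$ with $c_1^{2/N}\ge e^{-\gamma/2}$. Then choose $\delta>0$ such that $p=p_c-2\delta$ is at least $\max\{p_0,p_c/2\}$ and Lemma \ref{lem:long} holds at $p$ for $n=N$. Let $\zeta'\sim\P_\delta$ be independent of $\omega$ and $\zeta$. An edge belongs to $\omega\cup\zeta\cup\zeta'$ with probability at most $p_c-\delta+\beta^{1+\ell(e)}$. By Proposition \ref{prop:spread} and finite energy, it suffices to find an infinite cluster in this union.

Let $x_j=2^j$ and $H_j=\lceil e^{\gamma x_j}\rceil$. By Lemma \ref{lem:vertical} and Borel--Cantelli, for all large $j$ there is a vertical crossing $\Gamma_j$ of $\ol{[0,x_j]\times[T_0,H_{j+1}]}$ in $\omega\cup\zeta$.

The rectangle $[0,x_{j+1}]\times[T_0,H_j]$ contains at least $cH_j$ disjoint horizontal strips of height $N$. Each is crossed horizontally in $\omega$ with probability at least $c_1^{x_{j+1}/N}\ge e^{-\gamma x_j/2}$. Almost surely, at least $j^2$ of them are crossed for all large $j$.

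Each of these crossings shares a fibre with $\Gamma_j$ and a fibre with $\Gamma_{j+1}$. Given $\omega$ and $\zeta$, all edges of the two fibres belong to $\zeta'$ with probability at least $\delta^{2k}$, independently for different strips. So $\Gamma_j$ is connected to $\Gamma_{j+1}$ for all large $j$, almost surely. This proves part (i). \qed

\subsection{Zero lower density}

Let $\underline d(\Lambda)=0$ and $0<p<p_c$. We use exponential decay on $\S_k$ \cite{AB,AV}: under $\P_p$, a given vertex is joined to distance $M$ with probability at most $e^{-cM}$.

Partition $\S_k^+$ into the blocks $\ol{Mz+[0,M)^2}$, $z\in\Z_+^2$. For a coarse edge $f$, let $\mathcal E_f$ be the set of the $M(k+1)$ edges between the two corresponding blocks. Call $j$ \emph{dirty} if $\Lambda$ meets $[(j-1)M,(j+2)M]$, and \emph{clean} otherwise. The coarse edges from $(j,t)$ to $(j+1,t)$ and to $(j,t+1)$ get the label of $j$.

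Declare a dirty edge $f$ open if some edge of $\mathcal E_f$ is open. Declare a clean edge $f$ open if an endpoint of some edge of $\mathcal E_f$ is joined to distance $M$. An infinite open path from $o$ yields an infinite coarse cluster of the origin.

The dirty edges are independent, and each is closed with probability at least $\sigma=(1-q)^{M(k+1)}$. Condition on their states. The clean edges remain finitely dependent, and each of them involves a bounded number of the sets $\mathcal E_{f'}$ with $f'$ dirty. Conditioning on $f'$ being closed can only lower the probability that a clean edge is open. Conditioning on $f'$ being open multiplies it by at most $1/p$. So a clean edge is open with conditional probability at most $CMe^{-cM}$.

Fix $M$ large and apply \cite{LSS} to the complementary events. The coarse model is then dominated by the independent model in which clean edges are open with probability $0.01$ and dirty edges with probability $1-\sigma$.

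Since $\underline d(\Lambda)=0$, we can let $W\to\infty$ along a sequence for which only $o(W)$ indices $j\le W$ are dirty. Let $H=\lceil e^W\rceil$. By \eqref{eq:dual}, the rectangle $[0,W]\times[0,H]$ is crossed horizontally with probability at most $(H+2)(0.03)^We^{o(W)}$, which tends to $0$. Each of its $H$ rows of vertical edges is entirely closed with probability at least $(0.99)^We^{-o(W)}$, so some such row is closed with probability tending to $1$. The coarse cluster of the origin is therefore almost surely finite. This proves part (ii). \qed

\section{Proof of Theorem \ref{thm:Zd}}\label{sec:Zd}

\subsection{Proof of Proposition \ref{prop:entropy}}

The argument is a conditional form of Shearer's inequality \cite{CGFS}. Put $\omega'=\omega\cup\xi$. Let $\mathbf P$ and $\mathbf Q$ be the laws of $(\omega,\omega')$ when $\omega\sim\P_p$ and when $\omega\sim\nu$, respectively. Then $\KL(\mathbf Q\,\|\,\mathbf P)=\KL(\nu\,\|\,\P_p)$. Under $\mathbf P$, the variables $\omega_e$ are independent given $\omega'$.

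Order $E$. Let $d_e$ be the $\mathbf Q$-expectation of the relative entropy of the $\mathbf Q$-law of $\omega_e$ given $\omega'$ and $(\omega_f)_{f<e}$, with respect to the $\mathbf P$-law of $\omega_e$ given $\omega'$. The chain rule gives $\sum_ed_e\le\KL(\nu\,\|\,\P_p)$.

Fix $U$. By convexity, conditioning only on those $\omega_f$ with $f<e$ and $f\in U$ can only lower $d_e$. So, by the chain rule again, the relative entropy between the $\mathbf Q$-law and the $\mathbf P$-law of $(\omega',\omega|_U)$ is at most
\begin{equation}\label{eq:chain}
\KL(\nu'\,\|\,\P_{p'})+\sum_{e\in U}d_e .
\end{equation}

Consider the configuration equal to $\omega$ on $U$ and to $\omega'$ off $U$. It is a function of $(\omega',\omega|_U)$. Under $\mathbf P$ it has law $\mu^U$. Under $\mathbf Q$ it belongs to $\mathcal A$ almost surely, since it contains $\omega$. By the data processing inequality, $-\log\mu^U(\mathcal A)$ is at most \eqref{eq:chain}. Use $1-t\le-\log t$ and average over $U$. \qed

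\subsection{Growth from a large set}

Take $\beta$ from Proposition \ref{prop:spread} and let $N$ be a large even integer. A \emph{layer} is a random set of edges obtained as follows. Sample a Bernoulli subset of $\Z^{d-1}$ of density $\rho/512$, and let $\ell'(e)$ be the distance from $x(e)$ to this subset. Then include each edge independently with probability
\[
\tfrac1{512}\,\beta^{1+\ell'(e)}\,\mathbf 1\{\ell'(e)\le N\}.
\]
Probabilities involving a layer include the average over its environment. Since $d-1\ge2$,
\begin{equation}\label{eq:holes}
\P(\ell'(e)>r)\le e^{-cr^2}.
\end{equation}

Let $\mathcal T=[N/2,N]\times[0,N]^{d-1}$ and $\kappa=1/(d2^{d+1})$. Let $A$ be the event that at least $\kappa N$ vertices of $\mathcal T$ are joined to $o$ inside $B_N$. If $o\lr\infty$, then at least $N/2$ vertices of norm at least $N/2$ are joined to $o$ inside $B_N$. These vertices are covered by the $d2^d$ images of $\mathcal T$ under the symmetries of $B_N$. The mean-field bound $\P_p(o\lr\infty)\ge p-p_c$ (see \cite{DT}) therefore gives
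\begin{equation}\label{eq:start}
\P_p(A)\ge(p-p_c)/(d2^d)\qquad\text{for }p>p_c .
\end{equation}
The next two lemmas hold, with the same proofs, for each image of $\mathcal T$.

\begin{lemma}\label{lem:sources}
Let $\omega\sim\P_{p_c}$ and let $\zeta$ be an independent layer. As $N\to\infty$, uniformly over $S\subset B_N$ with $|S|\ge\sqrt N$, the probability that $\omega\cup\zeta$ belongs to $\mathcal A=\bigcup_{y\in S}(y+A)$ tends to $1$.
\end{lemma}

The proof makes influences small by averaging over translates, as in \cite{BKS}. It then uses hypercontractivity as in \cite{KKL}, with sprinkling viewed as a noise operator as in \cite{L}.

\begin{proof}
Let $E$ be the edge set of $B_{2N}$, and put
\[
\lambda=\log N,\qquad h_0=\exp(-\lambda^{2/3}),\qquad h=\lambda^{-1/4}.
\]
By the mean value theorem, there is $p\in[p_c+h_0,p_c+2h_0]$ at which $\frac{d}{dp}\P_p(A)\le1/h_0$. Let $p'=p+h(1-p)$, and let $U=\{e\in E:\ell'(e)>c_2\log\lambda\}$, where $c_2>0$ is small in terms of $\beta$.

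Given the environment of the layer, every edge of $E\setminus U$ belongs to $\omega\cup\zeta$ with probability at least $p'$, for large $N$. Every edge with $\ell'(e)\le c_2\lambda^{2/3}$ belongs to it with probability at least $p$. By \eqref{eq:holes}, all edges of $E$ satisfy this last condition, except with probability $CN^d\exp(-c\lambda^{4/3})=o(1)$. It therefore suffices to show that $\E[1-\mu^U(\mathcal A)]\to0$.

We apply Proposition \ref{prop:entropy} with $\alpha=\exp(-c(\log\lambda)^2)$, as given by \eqref{eq:holes}, and
\[
f=\frac1{|S|}\sum_{y\in S}\mathbf 1_{y+A},\qquad d\nu=\frac{f}{\E_pf}\,d\P_p .
\]
The measure $\nu$ is supported on $\mathcal A$. By \eqref{eq:start}, $\E_pf\ge ch_0$. Since $f\le1$, we get $\KL(\nu\,\|\,\P_p)\le2\lambda^{2/3}$ for large $N$. Thus $\alpha\,\KL(\nu\,\|\,\P_p)\to0$.

It remains to bound $\KL(\nu'\,\|\,\P_{p'})$. Let $\nabla_ef\in[0,1]$ be the change in $f$ when $e$ is switched from closed to open, and let $I_e=\E_p\nabla_ef$. By Russo's formula and translation invariance,
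\begin{equation}\label{eq:infl}
\sum_eI_e\le\frac1{h_0},\qquad\max_eI_e\le\frac1{h_0|S|}.
\end{equation}
The second bound holds because $I_e$ is an average of the influences on $A$ of $|S|$ distinct edges.

Let $\chi\sim\P_p$, and let $\chi'$ be its union with an independent sample of $\P_h$. The density of $\nu'$ with respect to $\P_{p'}$ is $\E[f(\chi)\mid\chi']/\E_pf$. The correlation $\varrho$ between $\chi_e$ and $\chi'_e$ satisfies
\[
\varrho^2=\frac{p(1-p')}{p'(1-p)}\le1-h .
\]
Let $\hat f(Y)$, $Y\subset E$, be the Fourier--Walsh coefficients of $f$ under $\P_p$. Let $T_\varrho$ be the operator that multiplies the coefficient of $Y$ by $\varrho^{|Y|}$. Then
\[
\operatorname{Var}\big(\E[f(\chi)\mid\chi']\big)=\sum_{Y\ne\emptyset}\varrho^{2|Y|}\hat f(Y)^2\le\sum_e\|T_\varrho\nabla_ef\|_2^2 .
\]
As $p$ is bounded away from $0$ and $1$, hypercontractivity (see \cite{DS}) gives $\|T_\varrho g\|_2\le\|g\|_{2-ch}$ for every $g$. Since $0\le\nabla_ef\le1$, each term on the right is at most $I_e^{1+ch/2}$. Relative entropy is bounded by the variance of the density, so \eqref{eq:infl} yields
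\[
\KL(\nu'\,\|\,\P_{p'})\le\frac{(h_0|S|)^{-ch/2}}{h_0(\E_pf)^2}\le C\exp\big(4\lambda^{2/3}-c\lambda^{3/4}/4\big)\longrightarrow0 .\qedhere
\]
\end{proof}

We now allow the starting set to be an explored cluster, whose boundary may be closed. Let $\mathcal C$ be a finite set of vertices, let $\omega\sim\P_p$, and let $\zeta,\zeta'$ be layers, all independent. Let $\mathcal C'$ consist of $\mathcal C$ and the vertices reached from $\mathcal C$ by a path in $B_{2N}$ of the following kind: its first edge is in $\zeta'$, and its other edges are in $\omega\cup\zeta$ and do not touch $\mathcal C$. The next lemma adapts the sprinkling step of Grimmett and Marstrand \cite{GM}.

\begin{lemma}\label{lem:grow}
There is $\kappa'>0$ such that the following holds for all large $N$ and all $p\le p_c$ close enough to $p_c$ in terms of $N$. If $S\subset\mathcal C\cap B_N$ and $|S|\ge\sqrt N$, then
\[
\P\big(|\mathcal C'\cap(S+\mathcal T)|\ge\kappa'N\big)\ge15/16 .
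\]
\end{lemma}

\begin{proof}
The event depends only on edges of $B_{2N}$, so it suffices to prove the bound $61/64$ at $p=p_c$. Fix $R$ with $\P(\ell'(e)>R)\le1/64$, and put $h=\beta^{1+R}/512$. Fix $J$ with $1-(1-h)^J\ge p_c+\beta$. These constants do not depend on $N$.

For a set of edges $F$, let $g(F)$ be the value of $|\mathcal C'\cap(S+\mathcal T)|$ when $\zeta'$ is replaced by $F$. The function $g$ is increasing and satisfies $g(F\cup F')\le g(F)+g(F')$. It is determined by the restriction $\chi$ of $\omega\cup\zeta$ to the edges not touching $\mathcal C$.

If $\omega\cup\zeta\in\mathcal A$, then $g(\omega\cup\zeta)\ge\kappa N$, as we see by considering the last exit of each path from $\mathcal C$. Let $\xi_1,\dots,\xi_J$ be independent samples of $\P_h$. Given $\chi$ and the environment of $\zeta$, the edges touching $\mathcal C$ belong to $\omega\cup\zeta$ independently, with probabilities at most $p_c+\beta$. They are thus dominated by $\xi_1\cup\dots\cup\xi_J$. By Jensen's inequality and subadditivity,
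\[
\P\big(g(\xi_1)<\kappa N/J\big)^J\le\E\Big[\P\big(g(\xi_1)<\kappa N/J\,\big|\,\chi\big)^J\Big]\le\P\big(g(\xi_1\cup\dots\cup\xi_J)<\kappa N\big)\le\P(\omega\cup\zeta\notin\mathcal A).
\]
By Lemma \ref{lem:sources}, $g(\xi_1)\ge\kappa N/J$ with probability at least $63/64$ for large $N$.

We can couple $\zeta'$ so that it contains every edge of $\xi_1$ with $\ell'(e)\le R$. Here $\ell'$ refers to the environment of $\zeta'$, which is independent of $\xi_1$ and $\chi$. To each vertex outside $\mathcal C$ counted by $g(\xi_1)$, assign the first edge of a path reaching it. That edge has $\ell'(e)>R$ with conditional probability at most $1/64$. By Markov's inequality, $g(\zeta')\ge g(\xi_1)/2$ with probability at least $62/64$. The lemma follows with $\kappa'=\kappa/(2J)$.
\end{proof}

\subsection{The renormalization}

We follow the dynamic scheme of \cite{GM,DKT}, using a fresh layer at every step. Fix $N$ large, and fix $p=p_c-\delta\ge p_c/2$ as in Lemma \ref{lem:grow}. Let $\omega\sim\P_p$ and take $512$ independent layers. We can couple their environments so that all are contained in $\Lambda$. Given the environments, the union of $\omega$ and the layers is a product measure with parameters at most $p+\beta^{1+\ell(e)}$. We show that $o$ percolates in this union with positive probability.

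For $z\in\Z^2$, let $\hat z=(2Nz,0,\dots,0)\in\Z^d$. Since $d\ge3$, both coordinates of $z$ are transverse to the lines. We grow a finite set $\mathcal C$ of vertices connected to $o$, and inspect $\omega$ only on edges touching $\mathcal C$. Say that $z$ is \emph{reached} if $B_N(\hat z)$ contains at least $N^{2/3}$ vertices of $\mathcal C$. With positive probability, the segment from $o$ to $Ne_1$ is open in $\omega$. We condition on this and start with $\mathcal C$ equal to the segment, so that $0$ is reached.

Suppose that $z$ is reached. We test the coarse edge from $z$ to $z+e_1$ as follows; the other three directions are symmetric. Use coordinates centred at $\hat z$, and start from $N^{2/3}$ or more vertices of $\mathcal C\cap B_N$.
\begin{enumerate}
\item Keep a subset $S$ of at least $\sqrt N$ of these vertices on which each of the coordinates $y_2,\dots,y_d$ has constant sign. Orient $\mathcal T$ against these signs, so that $|y_j|\le N$ on $S+\mathcal T$ for all $j\ge2$.
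\item Replace $\mathcal C$ by $\mathcal C'$, using two layers. The test fails if $\mathcal C'$ has fewer than $\kappa'N$ vertices in $S+\mathcal T$.
\item Otherwise, all these vertices have $y_1\le2N$. If at least half of them have $y_1\ge N$, then $z+e_1$ is reached and the test succeeds. If not, return to item 1 with those that have $y_1<N$.
\end{enumerate}
Each round raises the minimum of $y_1$ by at least $N/2$, so there are at most four rounds.

Choose the two layers of a round according to the class of $z$ modulo $4$, the direction, and the number of the round. This takes $16\cdot4\cdot4\cdot2=512$ layers. A layer restricted to $B_{2N}(\hat z)$ depends on its environment only in the projection of $B_{3N}(\hat z)$ onto $\Z^{d-1}$. These projections are disjoint for distinct $z$ in the same class.

Hence, if each coarse edge is tested at most once, the layers used in a round are independent of the past. Also, determining $\mathcal C'$ reveals $\omega$ only on edges touching $\mathcal C'$. So Lemma \ref{lem:grow} applies conditionally in every round, and each test succeeds with conditional probability at least $3/4$.

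Test, one at a time, the untested coarse edges leading from a reached vertex to an unreached one. The reached set dominates the cluster of the origin in bond percolation on $\Z^2$ with parameter $3/4$ (see \cite{GM}). It is therefore infinite with positive probability.

By Proposition \ref{prop:spread}, the set of environments $\Lambda$ with $\P^\Lambda_{p_c-\delta,q}(o\lr\infty)>0$ has positive probability. By finite energy, this set is invariant under translations of $\Z^{d-1}$. By ergodicity it has probability one, which proves Theorem \ref{thm:Zd}. \qed

\begin{thebibliography}{99}

\bibitem{AB} {\sc Aizenman M. and Barsky D.J.}: Sharpness of the phase transition in percolation models. \textit{Commun. Math. Phys.}, \textbf{108}, 489--526, 1987.

\bibitem{AG} {\sc Aizenman M. and Grimmett G.}: Strict monotonicity for critical points in percolation and ferromagnetic models. \textit{J. Stat. Phys.}, \textbf{63}, 817--835, 1991.

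\bibitem{AV} {\sc Antunovi\'c T. and Veseli\'c I.}: Sharpness of the phase transition and exponential decay of the subcritical cluster size for percolation on quasi-transitive graphs. \textit{J. Stat. Phys.}, \textbf{130}, 983--1009, 2008.

\bibitem{BKS} {\sc Benjamini I., Kalai G. and Schramm O.}: First passage percolation has sublinear distance variance. \textit{Ann. Probab.}, \textbf{31}, 1970--1978, 2003.

\bibitem{BSSS} {\sc Borel E., S\'a M., Sanchis R. and Silva R.W.C.}: Near-critical percolation with sparse reinforcements. arXiv:2608.17073, 2026.

\bibitem{CSS} {\sc Castro M.B., Sanchis R. and Silva R.W.C.}: Critical percolation on slabs with random columnar disorder. arXiv:2408.10927, 2024.

\bibitem{CGFS} {\sc Chung F.R.K., Graham R.L., Frankl P. and Shearer J.B.}: Some intersection theorems for ordered sets and graphs. \textit{J. Combin. Theory Ser. A}, \textbf{43}, 23--37, 1986.

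\bibitem{DS} {\sc Diaconis P. and Saloff-Coste L.}: Logarithmic Sobolev inequalities for finite Markov chains. \textit{Ann. Appl. Probab.}, \textbf{6}, 695--750, 1996.

\bibitem{DHKS} {\sc Duminil-Copin H., Hil\'ario M.R., Kozma G. and Sidoravicius V.}: Brochette percolation. \textit{Israel J. Math.}, \textbf{225}, 479--501, 2018.

\bibitem{DKT} {\sc Duminil-Copin H., Kozma G. and Tassion V.}: Upper bounds on the percolation correlation length. In \textit{In and Out of Equilibrium 3}, Progress in Probability, Birkh\"auser, 347--369, 2021.

\bibitem{DT} {\sc Duminil-Copin H. and Tassion V.}: A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \textit{Commun. Math. Phys.}, \textbf{343}, 725--745, 2016.

\bibitem{F} {\sc Fendley P.}: Parafermionic edge zero modes in $\Z_n$-invariant spin chains. \textit{J. Stat. Mech.}, P11020, 2012.

\bibitem{G} {\sc Grimmett G.}: \textit{Percolation}, second edition. Springer, 1999.

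\bibitem{GM} {\sc Grimmett G.R. and Marstrand J.M.}: The supercritical phase of percolation is well behaved. \textit{Proc. Roy. Soc. London Ser. A}, \textbf{430}, 439--457, 1990.

\bibitem{GLSS} {\sc Guedes I., Lima P.C., S\'a M. and Sanchis R.}: Phase transition on randomly horizontally stretched square lattice. arXiv:2508.11763, 2025.

\bibitem{HSST} {\sc Hil\'ario M.R., S\'a M., Sanchis R. and Teixeira A.}: Phase transition for percolation on a randomly stretched square lattice. \textit{Ann. Appl. Probab.}, \textbf{33}, 3145--3168, 2023.

\bibitem{KKL} {\sc Kahn J., Kalai G. and Linial N.}: The influence of variables on Boolean functions. In \textit{Proc. 29th FOCS}, 68--80, 1988.

\bibitem{LV} {\sc Leproult L. and Vares M.E.}: Critical oriented percolation enhanced along random supercritical horizontal lines. arXiv:2610.18312, 2026.

\bibitem{L} {\sc Lifshitz N.}: Hypergraph removal lemmas via robust sharp threshold theorems. \textit{Discrete Anal.}, 2020.

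\bibitem{LSS} {\sc Liggett T.M., Schonmann R.H. and Stacey A.M.}: Domination by product measures. \textit{Ann. Probab.}, \textbf{25}, 71--95, 1997.

\bibitem{MW} {\sc McCoy B.M. and Wu T.T.}: Theory of a two-dimensional Ising model with random impurities. I. Thermodynamics. \textit{Phys. Rev.}, \textbf{176}, 631--643, 1968.

\bibitem{NTW} {\sc Newman C.M., Tassion V. and Wu W.}: Critical percolation and the minimal spanning tree in slabs. \textit{Comm. Pure Appl. Math.}, \textbf{70}, 2084--2120, 2017. arXiv:1512.09107.

\bibitem{P} {\sc Peschel I.}: Surface magnetization in inhomogeneous two-dimensional Ising lattices. \textit{Phys. Rev. B}, \textbf{30}, 6783--6784, 1984.

\bibitem{SML} {\sc Schultz T.D., Mattis D.C. and Lieb E.H.}: Two-dimensional Ising model as a soluble problem of many fermions. \textit{Rev. Mod. Phys.}, \textbf{36}, 856--871, 1964.

\end{thebibliography}
\end{document}
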